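\documentclass[reqno]{amsart}
\usepackage[letterpaper,hmarginratio=1:1]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\bbH}{\mathbb H}
\newcommand{\bbT}{\mathbb T}
\newcommand{\cD}{\mathcal D}
\newcommand{\cS}{\mathcal S}
\newcommand{\cX}{\mathcal X}
\newcommand{\cL}{\mathcal L}
\newcommand{\fM}{\mathfrak M}
\newcommand{\fE}{\mathfrak E}
\newcommand{\bH}{\boldsymbol H}
\newcommand{\bA}{\boldsymbol A}
\newcommand{\bV}{\boldsymbol V}
\newcommand{\iu}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\renewcommand{\Re}{\operatorname{Re}}
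\renewcommand{\Im}{\operatorname{Im}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\title{Mobility Edges for the Anderson Model on Bethe Lattices of Every Degree}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We determine the spectral decomposition of the Anderson model on the Bethe lattice for every branching number $K\ge2$ and every disorder strength. If the potential has a square-integrable density, then the spectrum is purely absolutely continuous on an open set, given by the criterion of Abou-Chacra, Thouless, and Anderson, and pure-point on its complement. In particular, there is no singular continuous spectrum. For a class of analytic densities that includes the Gaussian and Cauchy laws, we show that the two phases are separated by finitely many mobility edges. Aggarwal and Lopatto proved this for sufficiently large $K$. We also extend their description of the edges at large $K$ to a class of densities that allows compact support.
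\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Background}
The Anderson model \cite{And58} describes a quantum particle hopping on a graph in a random potential. On graphs of high enough dimension, its spectrum is expected to split into localized (pure-point) and delocalized (absolutely continuous) intervals, which meet at energies called \emph{mobility edges}. For the Bethe lattice with branching number $K$, Abou-Chacra, Thouless, and Anderson \cite{ATA73} predicted that the transition occurs where the leading eigenvalue of a certain integral operator equals $1/K$.

Both phases are known to occur on this graph. Localization at strong disorder or large energy was proved in \cite{AM93,Aiz94}, and delocalization at weak disorder in \cite{Kle98}; see also \cite{ASW06,FHS07,JL26}. Aizenman and Warzel \cite{AW13} proved, for regular densities of full support, that the sign of a free energy function determines the spectral type. Their criterion says nothing about the energies where this function vanishes, and they left open the regularity needed to conclude that the two phases exhaust the spectrum. Bapst \cite{Bap14} used it to locate the transition asymptotically as $K\to\infty$.

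A sharp transition was first proved by Aggarwal and Lopatto \cite{AL25}. They take the hopping strength $t=g(K\ln K)^{-1}$ and a strictly positive, differentiable density $\rho$ that satisfies decay and regularity conditions and crosses the level $1/(4g)$ transversally. For $K$ sufficiently large, they find exactly one mobility edge near each crossing. For fixed $K$, the closest result we know is that of Drogin and Smart \cite{DS25}. At weak disorder, it determines the spectral type outside small windows around $\pm(K+1)t$.

Here we treat every $K\ge 2$ and every disorder strength, and we exclude no energies.

\subsection{Results}
Fix an integer $K\ge2$ and a real number $t>0$. Let $\bbT$ be the rooted tree in which every vertex has $K$ children, and let $\bA$ be its adjacency operator. Let $\bV$ act by multiplication by independent random variables $(V_v)_{v\in\bbT}$ with a common density $\rho$. We study
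\[
\bH=-t\bA+\bV
\]
on $\ell^2(\bbT)$. Our results also hold on the $(K+1)$-regular tree; see Remark~\ref{r:regular}. We assume throughout that $\rho\in L^2(\R)$, as is the case for every bounded density.

\begin{definition}\label{d:main}
A probability law $p$ on $\R$ is a \emph{real solution} at $E\in\R$ if
\begin{equation}\label{e:rde}
\frac{t^2}{V-E-X_1-\dots-X_K}\quad\text{has law }p,
\end{equation}
where $V$ has density $\rho$, the $X_i$ have law $p$, and all are independent. Given such a $p$, let $\nu$ be the density of $W=V-E-X_1-\dots-X_{K-1}$. The \emph{transfer operator} on $L^2(\R)$ is
\begin{equation}\label{e:T}
(Tf)(x)=\int_\R \nu(x+y)\,\frac{t}{|y|}\,f\Big(\frac{t^2}{y}\Big)\,dy .
\end{equation}
We denote its spectral radius by $\lambda(E,p)$ and set $\Lambda(E)=K\inf_p\lambda(E,p)$, where $p$ ranges over the real solutions at $E$. Finally, let
\[
\cS=\big\{E\in\R:\dist(E,\supp\rho)<2t\sqrt K\big\},\qquad
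\cD=\big\{E\in\cS:\Lambda(E)>1\big\}.
\]
\end{definition}

The almost sure spectrum of $\bH$ is the closure of $\cS$ (see \cite{AW13}). Our first theorem gives its type everywhere. It applies, for instance, to the uniform distribution.

\begin{theorem}\label{t:dichotomy}
For every $K\ge2$, every $t>0$, and every density $\rho\in L^2(\R)$, the set $\cD$ is open and bounded, and the following hold almost surely.
\begin{enumerate}
\item The spectrum of $\bH$ is purely absolutely continuous on $\cD$, and the spectral measure of every vertex has positive density almost everywhere on $\cD$.
\item The spectrum of $\bH$ is pure-point on $\R\setminus\cD$.
\end{enumerate}
In particular, $\bH$ has no singular continuous spectrum.
\end{theorem}

We call $\rho$ \emph{strip-analytic} if, for some $a,C>0$, it extends holomorphically to $\{|\Im x|<2a\}$ and satisfies $|\rho(x)|\le C(1+|x|)^{-2}$ there. Examples are the Gaussian and Cauchy densities, and the convolution of any compactly supported law with an arbitrarily narrow Gaussian. For such densities $\cS=\R$.

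\begin{theorem}\label{t:main}
Let $K\ge2$ and $t>0$, and let $\rho$ be strip-analytic. Then $\Lambda(E)=1$ has finitely many solutions. Among them are $\fM_1<\dots<\fM_{2n}$, for some $n\ge0$, such that almost surely the spectrum of $\bH$ is purely absolutely continuous on
\[
[\fM_1,\fM_2]\cup\dots\cup[\fM_{2n-1},\fM_{2n}]
\]
and pure-point on the complement. Moreover, the averaged spectral measure of the root has a real-analytic density near every point of $\R\setminus\cD$, and in particular near every $\fM_j$.
\end{theorem}

For every $K\ge2$, we have $n\ge1$ when $t$ is large, since absolutely continuous spectrum is then present \cite{Kle98,ASW06}. When $K$ is large, the edges can be counted and located without analyticity.

\begin{theorem}\label{t:large}
Fix $g,\delta>0$ and a Lipschitz density $\rho$ with $\rho'\in L^1(\R)$. Suppose that whenever $\rho(\fE)=1/(4g)$, one of the bounds $\rho'\ge\delta$ and $\rho'\le-\delta$ holds almost everywhere on $[\fE-2\delta,\fE+2\delta]$. Label these points, whose number is finite and even, by $\fE_1<\dots<\fE_{2n}$. There exist $K_0,C>0$, depending on $g$, $\delta$, and $\rho$, such that for $K\ge K_0$ and $t=g(K\ln K)^{-1}$ we have $\cD=\bigcup_{j=1}^n(\fM_{2j-1},\fM_{2j})$, where
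\begin{equation}\label{e:location}
|\fM_j-\fE_j|<\delta,\qquad
\Big|4g\rho(\fM_j)-1+\frac{\ln\ln K}{\ln K}\Big|\le\frac{C}{\ln K}.
\end{equation}
\end{theorem}

Every pair $(\rho,g)$ allowed in the main theorem of \cite{AL25} satisfies these hypotheses. We do not need $\rho$ to be positive, to decay quadratically, or to have finitely many critical points. In particular, $\rho$ may have compact support, a case left open there. The dependence of $K_0$ on $\rho$ is discussed in Remark~\ref{r:uniform}.

\begin{remark}
At a fixed $K$, we do not prove that $\cD$ has finitely many components for densities that are not strip-analytic, such as the uniform density. Theorem~\ref{t:main} also does not determine $n$.
\end{remark}

\subsection{Related Works}
A localization transition on the Bethe lattice was announced by Kunz and Souillard in \cite{KS83}. Liu and Lopatto \cite{LL26} recently studied the mobility edge on random regular graphs.

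Up to a reflection, \eqref{e:T} is the adjoint of the operator of \cite{ATA73,Bap14,AL25} at the fractional moment exponent $s=1$. Its treatment on $L^2(\R)$, as a unitary inversion followed by a convolution, goes back to the one-dimensional work \cite{KS80}. Averages of M\"obius maps, acting on $L^2$ of the hyperbolic plane, were used by Becker and Oltman \cite{BO26} to exclude absolutely continuous spectrum for slightly supercritical percolation on trees.

\subsection{Proof Ideas}
We use neither the free energy nor the delocalization criterion of \cite{AW13}.

\subsubsection{Localization}
A real solution can be realized on the whole tree as an invariant recursive tree process, in the sense of \cite{AB05}. This gives a pointwise solution of $(\bH-E)\psi=\delta_0$. If $K\lambda\le1$, strict concavity of the square root forces $\psi\in\ell^2$. The argument includes the critical case $K\lambda=1$, which resembles the boundary case for branching random walks \cite{BK05}.

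\subsubsection{Delocalization}
Suppose that the Green function becomes real as the spectral parameter approaches $E$. Along a path in the tree, its recursion then becomes a random walk on the hyperbolic plane. A non-real value at any one of the $K^N$ vertices at depth $N$ can propagate to the root, and these events are essentially disjoint. So the $N$-step return probability of the walk is at most $K^{-N}$. We show that this probability decays no faster than $\lambda^N$ on the exponential scale, which is an elementary weak form of the local limit theorem of \cite{Bou81}. Hence $K\lambda\le1$.

\subsubsection{Finiteness}
We replace the monotonicity in $E$ used in \cite{AL25} by analyticity. As in \cite{CK86,AK92,Kle98}, we write the recursion in terms of a Hankel transform. Acosta and Klein \cite{AK92,Kle98} applied the implicit function theorem to this equation near exactly solvable models. Our new input is that the linearized equation is invertible \emph{whenever} $K\lambda\le1$. We prove this by dominating the linearization by $KT$, through a concrete version of Herz's majorization principle \cite{Her70}.

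\section{Proof Outline}

In this section we state the main intermediate results and deduce the three theorems from them.

\subsection{Notation and Conventions}
We write $\bbH$ for the open upper half-plane, $0$ for the root, $|v|$ for the depth of $v$, and $\mu_v$ for the spectral measure of $\bH$ at $\delta_v$. Dividing $\bH$, $E$, and the $X_i$ by $t$ replaces $T$ by a unitarily equivalent operator. We therefore set $t=1$, except when discussing Theorem~\ref{t:large}.

We factor $T=R_\nu J$, where
\[
(Jf)(y)=\frac{t}{|y|}f\Big(\frac{t^2}{y}\Big),\qquad (R_\nu f)(x)=\int_\R\nu(x+y)f(y)\,dy .
\]
Both factors are self-adjoint on $L^2(\R)$, with $J^2=I$ and $\|R_\nu\|\le\|\nu\|_1$. We let $q$ be the density of the denominator in \eqref{e:rde}. Then $\|q\|_2,\|\nu\|_2\le\|\rho\|_2$, and $p$ has the density $p(x)=t^2x^{-2}q(t^2/x)$.

For $w\in\R$, let $M_w(\zeta)=1/(w-\zeta)$, which is a M\"obius automorphism of $\bbH$. When $t=1$,
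\begin{equation}\label{e:Tmobius}
(Tf)(x)=\E\big[|M_W'(x)|^{1/2}f(M_Wx)\big].
\end{equation}
The Poisson kernel $P_\zeta(x)=\Im\zeta/|x-\zeta|^2$ satisfies, for every automorphism $M$ of $\bbH$,
\begin{equation}\label{e:poisson}
|M'(x)|\,P_{M\zeta}(Mx)=P_\zeta(x).
\end{equation}

\subsection{Resolvent}
For $z\in\bbH$, let $\Gamma_v(z)$ be the diagonal resolvent entry at $v$ of the restriction of $\bH$ to the subtree rooted at $v$. The Schur complement formula gives
\begin{equation}\label{e:schur}
\Gamma_v(z)=\Big(V_v-z-\sum_{w\text{ child of }v}\Gamma_w(z)\Big)^{-1}.
\end{equation}
The $\Gamma_w$ in this sum are independent copies of $\Gamma_0$, and they are independent of $V_v$. We use the following standard facts on rank one perturbations.

\begin{lemma}[{\cite{SW86}, \cite[Theorems I.8 and II.2]{Sim95}}]\label{l:rankone}
Let $H$ be self-adjoint, let $\phi$ be a unit vector, and let $\mu^\alpha$ be the spectral measure of $\phi$ for $H+\alpha\phi\phi^*$.
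\begin{enumerate}
\item For every Borel set $B$, the integral $\int_\R\mu^\alpha(B)\,d\alpha$ is the Lebesgue measure of $B$.
\item For $\alpha\ne0$, the continuous part of $\mu^\alpha$ vanishes on $\{E:\int(x-E)^{-2}\mu^0(dx)<\infty\}$.
\item For $\alpha\neq0$, the singular part of $\mu^\alpha$ vanishes on the set of $E$ at which the Stieltjes transform of $\mu^0$ has a boundary value in $\bbH$.
\end{enumerate}
\end{lemma}

\subsection{Transfer Operator}
The next lemma is proved in Section~\ref{s:operator}.

\begin{lemma}\label{l:operator}
The following statements hold.
\begin{enumerate}
\item There is a real solution at every $E\in\R$, and $\Lambda(E)\to0$ as $|E|\to\infty$.
\item Let $p$ be a real solution at $E\in\cS$. Then $\nu>0$ almost everywhere, and $\lambda=\lambda(E,p)$ is a positive, isolated, algebraically simple eigenvalue of $T$. The rest of the spectrum lies in a disc of smaller radius. The eigenfunction $h$ can be taken positive almost everywhere, and $T^*Jh=\lambda Jh$.
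\item On $\cS$, the infimum defining $\Lambda$ is attained and $\Lambda$ is lower semicontinuous.
\end{enumerate}
\end{lemma}

\subsection{Localization and Delocalization Criteria}
The following complementary results are proved in Sections~\ref{s:loc} and~\ref{s:deloc}.

\begin{proposition}\label{p:loc}
Let $p$ be a real solution at $E\in\cS$ with $K\lambda(E,p)\le1$. Then almost surely $\int(x-E)^{-2}\mu_v(dx)<\infty$ for every $v$. Moreover, as $\eta\downarrow0$, $\Gamma_0(E+\iu\eta)$ converges almost surely to a random variable with law $p$.
\end{proposition}

\begin{proposition}\label{p:deloc}
Let $E\in\cS$. If $\Gamma_0(E+\iu\eta_k)$ converges in law to a real random variable along some sequence $\eta_k\downarrow0$, then $\Lambda(E)\le1$.
\end{proposition}

\subsection{Dependence on the Energy}
The last two inputs are proved in Sections~\ref{s:analytic} and~\ref{s:large}.

\begin{proposition}\label{p:analytic}
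Let $\rho$ be strip-analytic, and suppose that $\Lambda(E_0)\le1$. There are an open interval $I\ni E_0$ and a real-analytic function $\ell$ on $I$ such that $\Lambda\le\ell$ on $I$, with equality wherever $\Lambda\le1$. Moreover, $\E[\Gamma_0(z)]$ continues holomorphically from $\bbH$ across $I$.
\end{proposition}

\begin{proposition}\label{p:large}
Adopt the setting of Theorem~\ref{t:large}, and set $\kappa=4Kt\ln(1/t)$ and $I_j=[\fE_j-\delta,\fE_j+\delta]$. There is a constant $C$, depending only on $g$, $\delta$, $\|\rho'\|_1$, and $\|\rho'\|_\infty$, such that the following hold for $K\ge C$.
\begin{enumerate}
\item The real solution at each $E\in\R$ is unique.
\item For $E\in\cS$, we have $|\Lambda(E)-\kappa\rho(E)|\le C(\ln K)^{-1/2}$. If $\rho(E)\ge\delta^2$, the bound improves to $C(\ln K)^{-1}$.
\item The function $\Lambda$ is strictly monotone on each $I_j$.
\end{enumerate}
\end{proposition}

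\subsection{Proofs of Main Results}

\begin{proof}[Proof of Theorem~\ref{t:dichotomy}]
By Lemma~\ref{l:operator}, the set $\cD$ is open and bounded.

For almost every $E$, the boundary values $\Gamma_v=\Gamma_v(E+\iu0)$ almost surely exist and are finite and nonzero. For such $E$, \eqref{e:schur} gives $\Im\Gamma_0=|\Gamma_0|^2\sum_{|w|=1}\Im\Gamma_w$. Thus $\P(\Im\Gamma_0=0)$ equals its own $K$-th power, so it is $0$ or $1$; this is the zero--one law of \cite{AW13}. For $E\in\cD$, Proposition~\ref{p:deloc} excludes the value $1$. The Schur complement formula at a vertex $v$ also gives
\[
\Im\big(-\langle\delta_v,(\bH-z)^{-1}\delta_v\rangle^{-1}\big)\ge\sum_{w\text{ child of }v}\Im\Gamma_w(z).
\]
By Fubini's theorem, almost surely the Stieltjes transform of $\mu_v$ has a boundary value in $\bbH$ at almost every $E\in\cD$. This gives the positivity of the density.

Next, almost surely $\int(x-E)^{-2}\mu_v(dx)<\infty$ for almost every $E\notin\cD$. On $\cS\setminus\cD$, this follows from Lemma~\ref{l:operator}(3), Proposition~\ref{p:loc}, and Fubini's theorem. If $\dist(E,\supp\rho)>2\sqrt K=\|\bA\|$, then $E$ is in the resolvent set. Only countably many $E$ remain.

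Fix a potential with these two properties and add $\alpha$ to $V_v$. By Lemma~\ref{l:rankone}, for almost every $\alpha$ the resulting measure $\mu_v$ is absolutely continuous on $\cD$ and pure-point on $\R\setminus\cD$. Since $V_v$ has a density and is independent of the other entries, the same holds almost surely for the original $\mu_v$. (This is the averaging argument of \cite{SW86,JL00}.) The theorem follows because the $\delta_v$ form a basis.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main}]
Let $\mathcal C=\{E:\Lambda(E)=1\}$. This set is bounded, and it lies in the closed set $\R\setminus\cD$. Near any $E_0\notin\cD$, Proposition~\ref{p:analytic} identifies $\mathcal C$ with $\{\ell=1\}$ and $\cD$ with $\{\ell>1\}$. Hence $\mathcal C$ is closed and contains $\partial\cD$.

Since $\ell$ is analytic, every accumulation point of $\mathcal C$ is an interior point of $\mathcal C$. The set of accumulation points is therefore open, closed, and bounded, so it is empty. Thus $\mathcal C$ is finite.

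It follows that the closure of $\cD$ is a finite disjoint union of intervals $[\fM_{2j-1},\fM_{2j}]$ with endpoints in $\mathcal C$. It differs from $\cD$ by a finite set, which almost surely carries no spectral mass by Lemma~\ref{l:rankone}(1). Theorem~\ref{t:dichotomy} now gives the spectral types. The last claim follows from Proposition~\ref{p:analytic} and Stieltjes inversion.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:large}]
The intervals $I_j$ are disjoint, and $\rho\ge\delta^2$ on each of them. Also,
\begin{equation}\label{e:kappa}
\kappa=4g\Big(1+\frac{\ln\ln K-\ln g}{\ln K}\Big).
\end{equation}
Since $\rho$ is continuous and vanishes at infinity, $|4g\rho-1|$ is bounded below on the set of points at distance at least $\delta/2$ from all the $\fE_j$. By Proposition~\ref{p:large}(2), for large $K$ such a point lies in $\cD$ exactly when $4g\rho>1$ there. By Proposition~\ref{p:large}(3), the open set $\cD$ then has exactly one boundary point $\fM_j$ in each $I_j$. Approaching $\fM_j$ from both sides in Proposition~\ref{p:large}(2) gives $|\kappa\rho(\fM_j)-1|\le C/\ln K$. Together with \eqref{e:kappa}, this proves \eqref{e:location}.
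\end{proof}

\begin{remark}\label{r:uniform}
Apart from the quantities in Proposition~\ref{p:large}, $K_0$ depends only on the lower bound for $|4g\rho-1|$ just used. This dependence does not appear in the statement of \cite{AL25}, but it is needed. By Proposition~\ref{p:large}(2) and \eqref{e:kappa}, at a given large $K$ a local maximum of $\rho$ lying just below $1/(4g)$ produces an additional component of $\cD$.
\end{remark}

\section{Basic Properties of the Transfer Operator}\label{s:operator}

We use the following form of Jentzsch's theorem.

\begin{lemma}[{\cite[Theorem V.6.6]{Sch74}}]\label{l:jentzsch}
Let $T$ be a bounded integral operator on $L^2(\R)$ whose kernel is positive almost everywhere, and suppose that some power of $T$ is compact. Then the spectral radius of $T$ is a positive eigenvalue, whose eigenspace is spanned by an almost everywhere positive function. All other eigenvalues have smaller modulus.
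\end{lemma}

We also recall that a convolution of nonnegative integrable functions is lower semicontinuous. Indeed, truncating one factor writes it as an increasing limit of continuous functions.

\begin{proof}[Proof of Lemma~\ref{l:operator}]
\emph{Step 1.} For any law of the $X_i$, the random variable $X$ in \eqref{e:rde} satisfies
\begin{equation}\label{e:tight}
\P(|X|>r)\le\|\rho\|_2(2/r)^{1/2}\qquad\text{for all }r>0.
\end{equation}
The laws obeying \eqref{e:tight} form a convex, weakly compact set, on which the recursion acts continuously. As in \cite{AL25}, the Schauder--Tychonoff theorem gives a real solution.

Let $\chi_r$ denote multiplication by $\one_{[-r,r]}$, and write $R=R_\nu$. Then $R\chi_r$ has Hilbert--Schmidt norm at most $(2r)^{1/2}\|\rho\|_2$, and $J(I-\chi_r)=\chi_{1/r}J$. In particular,
\[
RJR=RJ(\chi_1R)+(R\chi_1)JR,
\]
so $T^2$ is compact. In $T^3=RJRJRJ$, write the middle factor $R$ as $\chi_rR\chi_r+(I-\chi_r)R+\chi_rR(I-\chi_r)$. This gives
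\[
\lambda(E,p)^3\le\|T^3\|\le\P(|W|\le2r)+2(2/r)^{1/2}\|\rho\|_2 .
\]
By \eqref{e:tight}, the first term tends to zero as $|E|\to\infty$, uniformly in $p$. Since $r$ is arbitrary, (1) follows.

\emph{Step 2.} Let $E\in\cS$. There are uncountably many $a\in\supp\rho$ with $|a-E|<2\sqrt K$. For each of them, the M\"obius map $M(x)=1/(a-E-Kx)$ is elliptic, and it has finite order for only countably many $a$. We may therefore choose $a$ so that $M$ is conjugate to an irrational rotation of the circle $\R\cup\{\infty\}$.

Take the lower semicontinuous versions
\[
q(y)=\int\rho(y+E+x_1+\dots+x_K)\prod_{i=1}^Kp(x_i)\,dx_i,\qquad p(x)=x^{-2}q(1/x).
\]
Then $O=\{x\ne0:p(x)>0\}$ is open and nonempty. If $x\in O$, then $p$ is bounded below near $x$. Since $a\in\supp\rho$, this gives $q(a-E-Kx)>0$. Hence $M(O)\subset O\cup\{\infty\}$.

Every backward orbit of $M$ meets $O$, so $O$ contains every point outside the countable orbit of $\infty$. Thus $p>0$ almost everywhere. Since $K\ge2$, the same is true of $\nu$.

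The kernel of $T$ is $\nu(x+1/y)/|y|$, so Lemma~\ref{l:jentzsch} applies. The nonzero spectrum of $T$ consists of isolated eigenvalues, because $T^2$ is compact. We have $T^*Jh=JRJh=\lambda Jh$. Finally, $(T-\lambda)f=h$ has no solution, since pairing it with $Jh$ would give $\langle h,Jh\rangle=0$. This proves (2).

\emph{Step 3.} Let $E_n\to E\in\cS$, and let $p_n$ be a real solution at $E_n$. By \eqref{e:tight}, a subsequence of $(p_n)$ converges weakly to a law $p$, which is a real solution at $E$. Along this subsequence $\nu_n\to\nu$ in $L^1$, because translates of $\rho$ vary continuously in $L^1$. So $T_n\to T$ in norm. The isolated eigenvalue $\lambda(E,p)$ is then a limit of spectral points of $T_n$, which gives $\liminf\lambda(E_n,p_n)\ge\lambda(E,p)$. Applying this to minimizing sequences proves (3).
\end{proof}

\section{The Localized Regime}\label{s:loc}

\begin{proof}[Proof of Proposition~\ref{p:loc}]
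\emph{Step 1.} For each $n$, take independent variables $(V_v)_{|v|<n}$ with density $\rho$ and $(X_v)_{|v|=n}$ with law $p$. For $|v|<n$, define
\begin{equation}\label{e:process}
X_v=\Big(V_v-E-\sum_{w\text{ child of }v}X_w\Big)^{-1}.
\end{equation}
These joint laws are consistent in $n$, since $p$ is a real solution. Kolmogorov's theorem gives a family $(V_v,X_v)_{v\in\bbT}$ that satisfies \eqref{e:process} at every vertex, and in which the $V_v$ are independent with density $\rho$. Its restrictions to the subtrees of the children $1,\dots,K$ of the root are independent copies of the whole family, and they are independent of $V_0$. We use these $V_v$ to define $\bH$.

Let $\psi(v)$ be the product of the $X_u$ along the path from $0$ to $v$, including both endpoints. By \eqref{e:process}, we have $(\bH-E)\psi=\delta_0$ pointwise.

\emph{Step 2.} We claim that $\psi\in\ell^2$ almost surely. Let $S_n=\sum_{|v|<n}\psi(v)^2$, and let $S_{n,i}$ be the same quantity for the subtree of the child $i$. Then $S_0=0$ and
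\[
S_{n+1}=X_0^2\Big(1+\sum_{i=1}^KS_{n,i}\Big).
\]
Let $h$ be the eigenfunction from Lemma~\ref{l:operator}, and set
\[
\xi=|X_0|\,h(X_0)=(Jh)(1/X_0),\qquad a_n=\E\big[h(X_0)S_n^{1/2}\big].
\]
Then $\xi>0$ almost surely, and $\E[\xi]=\langle q,Jh\rangle\le\|\rho\|_2\|h\|_2<\infty$. Conditionally on the subtree of the child $i$, we have $1/X_0=W-X_i$, where $W$ has density $\nu$. The conditional expectation of $\xi$ is therefore $(Th)(X_i)=\lambda h(X_i)$. It follows that $\E[\xi S_{n,i}^{1/2}]=\lambda a_n$.

For $x,y\ge0$, we have $\sqrt{x+y}\le\sqrt x+\sqrt y-\frac12\sqrt{\min(x,y)}$. We apply this to $S_{n,1}$ and $S_{n,2}$, and use subadditivity of the square root for the other terms, to get
\[
a_{n+1}=\E\Big[\xi\Big(1+\sum_{i}S_{n,i}\Big)^{1/2}\Big]
\le\E[\xi]+K\lambda a_n-\frac12\E\big[\xi\min(S_{n,1},S_{n,2})^{1/2}\big].
\]
By induction, each $a_n$ is finite. Since $K\lambda a_n\le a_n\le a_{n+1}$, we conclude that
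\[
\E\big[\xi\min(S_{n,1},S_{n,2})^{1/2}\big]\le2\E[\xi]\qquad\text{for all }n.
\]
By monotone convergence, $\min(S_{\infty,1},S_{\infty,2})<\infty$ almost surely. Independence gives $\P(S_\infty=\infty)^2=0$, which is the claim.

\emph{Step 3.} Since $\bV\psi=(\bA+E)\psi+\delta_0\in\ell^2$, the vector $\psi$ lies in the domain of $\bH$. For $v\ne0$ with parent $v_-$, construct $\psi^v$ in the same way on the subtree of $v$, and extend it by zero. Then $(\bH-E)\psi^v=\delta_v-X_v\delta_{v_-}$. By induction on $|v|$, every $\delta_v$ equals $(\bH-E)\phi_v$ for some $\phi_v$ in the domain. Hence $\int(x-E)^{-2}\mu_v(dx)\le\|\phi_v\|^2<\infty$.

Finally, let $\mu_\psi$ be the spectral measure of $\psi$. By dominated convergence,
\[
\Gamma_0(E+\iu\eta)=\int\frac{(x-E)^2}{x-E-\iu\eta}\,\mu_\psi(dx)\longrightarrow\langle\psi,(\bH-E)\psi\rangle=X_0.\qedhere
\]
\end{proof}

\begin{remark}\label{r:regular}
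On the $(K+1)$-regular tree, the root has $K+1$ children. Place independent copies of the above process on their subtrees, and define $X_0$ by \eqref{e:process}. Then $\psi$ is square-summable on each subtree, and Step~3 again shows that every $\delta_v$ lies in the range of $\bH-E$. The rest of the proof of Theorem~\ref{t:dichotomy} is unchanged, with the same set $\cD$. For the last claim of Theorem~\ref{t:main}, replace the exponent $K$ by $K+1$ in \eqref{e:dos} below.
\end{remark}

\section{The Delocalized Regime}\label{s:deloc}

Throughout this section, we adopt the hypotheses of Proposition~\ref{p:deloc} and write $z_k=E+\iu\eta_k$. By \eqref{e:schur} and the continuous mapping theorem, the limit law $p$ of $\Gamma_0(z_k)$ is a real solution at $E$. Let $W_1,W_2,\dots$ be independent with the corresponding density $\nu$, and set
\[
G_n=M_{W_1}\circ\dots\circ M_{W_n}.
\]
Let $d$ be the hyperbolic distance on $\bbH$. Fix $a\in\supp\rho$ with $|a-E|<2\sqrt K$, and let $\gamma$ be the root in $\bbH$ of $K\gamma^2-(a-E)\gamma+1=0$. Let $B$ be the open hyperbolic ball of radius $1$ about $\gamma$. The constants $c,C>0$ below may depend on $K$, $\nu$, and $B$.

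\subsection{Upper Bound on Return Probabilities}

\begin{lemma}\label{l:upper}
For every $N\ge1$, we have $\inf_{\zeta\in\overline B}\P(G_N\zeta\in B)\le K^{-N}$.
\end{lemma}

\begin{proof}
We first check that $\P(\Gamma_0(z_k)\in B)>0$ for large $k$. For the constant potential $a$, \eqref{e:schur} shows that $\Gamma_0(z_k)\to\gamma$. For fixed $k$, $\Gamma_0(z_k)$ is continuous in the potential for the product topology. Indeed, finitely supported vectors form a common core, so pointwise convergence of potentials implies strong resolvent convergence. Since the constant potential $a$ lies in the support of the law of the potential, the probability is positive.

Abbreviate $\Gamma_u=\Gamma_u(z_k)$. Since the limit law is real, there are $\varepsilon_k\to0$ with $\P(\Im\Gamma_0<\varepsilon_k)\to1$. For a vertex $v$ at depth $N$, with path $0=v_0,v_1,\dots,v_N=v$, let $\mathcal A_v$ be the event that
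\begin{enumerate}
\item $\Gamma_0\in B$ and $\Gamma_v\in B$;
\item $\Im\Gamma_{v_j}\ge\varepsilon_k$ for $1\le j\le N$;
\item $\Im\Gamma_u<\varepsilon_k$ for every child $u$ of $v_0,\dots,v_{N-1}$ that is not on the path.
\end{enumerate}
These $K^N$ events are disjoint, since (2) for one path contradicts (3) for another at the place where they separate. By symmetry,
\[
\P(\Gamma_0\in B)\ge K^N\P(\mathcal A_v)=K^N\,\P(\Gamma_v\in B)\,\P(\mathcal A_v\mid\Gamma_v\in B).
\]
As $\Gamma_v$ and $\Gamma_0$ have the same law, $\P(\mathcal A_v\mid\Gamma_v\in B)\le K^{-N}$.

The variables $V_{v_0},\dots,V_{v_{N-1}}$ and the off-path variables $\Gamma_u$ in (3) are mutually independent, and they are independent of $\Gamma_v$. Together with $\Gamma_v$, they determine $\mathcal A_v$ through \eqref{e:schur}. Hence there is a point $\zeta_k\in B$ such that $\mathcal A_v$ has probability at most $K^{-N}$ when $\Gamma_v$ is replaced by $\zeta_k$.

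Pass to a subsequence along which $\zeta_k\to\zeta\in\overline B$. By Skorokhod's theorem, we may assume that the off-path variables converge almost surely to independent variables with law $p$. The value at $v_j$ then converges almost surely to $M_{W_{j+1}}\circ\dots\circ M_{W_N}(\zeta)\in\bbH$, where the $W_j$ are independent with density $\nu$. So (2) eventually holds, and (1) eventually holds on the event $G_N\zeta\in B$. The probability of (3) tends to one. Fatou's lemma gives $\P(G_N\zeta\in B)\le K^{-N}$.
\end{proof}

\subsection{Lower Bound on Return Probabilities}
For integers $r\ge0$, let $\Omega_r=\{\zeta:r\le d(\zeta,\iu)<r+1\}$ and $\beta_n(r)=\P(G_n\iu\in\Omega_r)$.

\begin{lemma}\label{l:lower}
For all $n\ge1$, $r\ge0$, and $\zeta\in\overline B$, we have $\P(G_{2n+12}\zeta\in B)\ge ce^{-r}\beta_n(r)^2$.
\end{lemma}

\begin{proof}
Represent $M_w$ by $\left(\begin{smallmatrix}0&1\\-1&w\end{smallmatrix}\right)\in\mathrm{SL}_2(\R)$. Then
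\[
M_{w_1}M_{w_2}M_{w_3}=\begin{pmatrix}-w_2&w_2w_3-1\\1-w_1w_2&w_1w_2w_3-w_1-w_3\end{pmatrix}.
\]
This is a diffeomorphism from $\{w_2\ne0\}$ onto the matrices in $\mathrm{SL}_2(\R)$ with nonzero upper left entry. Since $\nu>0$ almost everywhere, $G_3$ has an almost everywhere positive density with respect to Haar measure. The density of $G_6$ is a convolution of two such densities, so it is everywhere positive and lower semicontinuous. It is therefore bounded below on compact sets.

We claim that
\begin{equation}\label{e:align}
\P\big(d(G_6\omega,\omega')\le3\big)\ge ce^{-r}\qquad\text{for all }\omega,\omega'\in\Omega_r .
\end{equation}
It suffices to prove this with $G_6$ replaced by a Haar-distributed element $M$ of the compact set $\{M:d(M\iu,\iu)\le1\}$. The law of $M\omega$ is invariant under rotations about $\iu$, and $r'=d(M\omega,\iu)$ lies in $[r-1,r+2]$. The circle of radius $r'$ about $\iu$ passes within distance $2$ of $\omega'$, and its length is $2\pi\sinh r'\le Ce^r$. This proves \eqref{e:align}.

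Now write $G_{2n+12}=M'G'MG$, where the four factors are independent, $G$ and $G'$ are distributed as $G_n$, and $M$ and $M'$ are distributed as $G_6$. Since $d((G')^{-1}\iu,\iu)=d(\iu,G'\iu)$, the points $G\iu$ and $(G')^{-1}\iu$ both lie in $\Omega_r$ with probability $\beta_n(r)^2$. By \eqref{e:align},
\[
\P\big(d(G'MG\iu,\iu)\le3\big)\ge ce^{-r}\beta_n(r)^2 .
\]
On this event, $G'MG\zeta$ lies in a compact set depending only on $B$. The function $\omega\mapsto\P(M'\omega\in B)$ is positive and lower semicontinuous, so it is bounded below on that set. The lemma follows.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{p:deloc}]
Lemmas~\ref{l:upper} and~\ref{l:lower} give $\beta_n(r)\le CK^{-n}e^{r/2}$. Let $f=P_\iu^{1/2}\in L^2(\R)$. By \eqref{e:Tmobius} and \eqref{e:poisson},
\[
\langle T^nf,f\rangle=\E\int_\R\big(P_\iu(x)P_{G_n^{-1}\iu}(x)\big)^{1/2}dx.
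\]
By \eqref{e:poisson}, the integral $\int(P_\iu P_\zeta)^{1/2}$ depends only on $s=d(\zeta,\iu)$. Taking $\zeta=\iu e^s$, we see that it equals
\[
\int_\R\frac{e^{s/2}\,dx}{\sqrt{(1+x^2)(e^{2s}+x^2)}}\le C(1+s)e^{-s/2}.
\]
Therefore,
\begin{equation}\label{e:coefficient}
\langle T^nf,f\rangle\le C\sum_{r\ge0}(1+r)\min\big(K^{-n},e^{-r/2}\big)\le Cn^2K^{-n}.
\end{equation}
On the other hand, by Lemma~\ref{l:operator}(2), the function $\langle(z-T)^{-1}f,f\rangle$ has a pole at $\lambda=\lambda(E,p)$ with residue $\langle f,Jh\rangle\langle h,f\rangle/\langle h,Jh\rangle>0$. For $z>\lambda$, this function equals $\sum_{n\ge 0}z^{-n-1}\langle T^nf,f\rangle$. If $\lambda>1/K$, then \eqref{e:coefficient} would keep the sum bounded as $z\downarrow\lambda$. Hence $\Lambda(E)\le K\lambda\le1$.
\end{proof}

\section{Analyticity of the Leading Eigenvalue}\label{s:analytic}

In this section we prove Proposition~\ref{p:analytic}. We first rewrite the inversion in \eqref{e:schur} as a unitary operator, then invert the linearized recursion, and finally apply the implicit function theorem.

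\subsection{The Hankel Transform}
Let $\cX$ be the complex Sobolev space $H^1(0,\infty)$, with $\|\phi\|_\cX^2=\|\phi\|_2^2+\|\phi'\|_2^2$. Its elements are continuous on $[0,\infty)$ and satisfy $\|\phi\|_\infty\le\|\phi\|_\cX$, so multiplication is a bounded bilinear map on $\cX$. Set $e_\zeta(u)=e^{\iu\zeta u}$. For a random variable $Z$ with $\Im Z\ge0$, let $\widehat Z(u)=\E[e^{\iu uZ}]$ for $u\ge0$. For bounded continuous $\phi$ and $\zeta\in\bbH$, let $\cL\phi(\zeta)=\int_0^\infty\phi(u) e_\zeta(u)\,du$.

The operator $U$ below is the Hankel-type transform of \cite{CK86,AK92,Kle98}. We derive the properties we need directly.

\begin{lemma}\label{l:hankel}
There is a unitary involution $U$ of $\cX$ with the following properties.
\begin{enumerate}
\item We have $\|(U\phi)'\|_2=\|\phi\|_2$ and $(U\phi)(0)=\phi(0)$.
\item If $\phi(0)=0$, then $\cL(U\phi)(\zeta)=\zeta^{-2}\cL\phi(-1/\zeta)$.
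\item If $\Im Z\ge0$ and $Z\neq0$ almost surely, and $\widehat Z\in\cX$, then $\widehat{-1/Z}=U\widehat Z$.
\item For $m\in\cX$, the operator $\phi\mapsto mU(m\phi)$ is compact.
\end{enumerate}
\end{lemma}

\begin{proof}
For bounded continuous $\phi$, set $\Phi_\phi(\zeta)=(1+\zeta^2)\cL\phi(\zeta)-\iu\zeta\phi(0)$. This function determines $\phi$, since $\Phi_\phi(\iu)=\phi(0)$ and $\cL$ is injective. For $\phi\in\cX$, integration by parts gives $\Phi_\phi(\zeta)=\int_0^\infty(\phi e_\zeta+\phi'e_\zeta')$. Since $\overline{e_\zeta}=e_{-\bar\zeta}$, it follows that the $e_\zeta$ with $\zeta\in\bbH$ span a dense subspace of $\cX$.

The two quantities
\[
\int_0^\infty e_\zeta\overline{e_\omega}\,du=\frac{\iu}{\zeta-\bar\omega},\qquad
\int_0^\infty e_\zeta'\overline{e_\omega'}\,du=\frac{\iu\zeta\bar\omega}{\zeta-\bar\omega}
\]
are exchanged by $(\zeta,\omega)\mapsto(-1/\zeta,-1/\omega)$. Thus $Ue_\zeta=e_{-1/\zeta}$ extends to a unitary involution with $\|(U\phi)'\|_2=\|\phi\|_2$.

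For $\Im\omega\ge0$, we have $\Phi_{e_\omega}(\zeta)=\iu(1-\zeta\omega)/(\zeta+\omega)$. For $\omega\ne0$, this gives
\begin{equation}\label{e:Phi}
\Phi_{e_{-1/\omega}}(\zeta)=\Phi_{e_\omega}(-1/\zeta).
\end{equation}
By density, $\Phi_{U\phi}(\zeta)=\Phi_\phi(-1/\zeta)$ for all $\phi\in\cX$. Taking $\zeta=\iu$ completes (1), and taking $\phi(0)=0$ gives (2). Setting $\omega=Z$ in \eqref{e:Phi} and taking expectations gives $\Phi_{\widehat{-1/Z}}=\Phi_{U\widehat Z}$, which proves (3).

For (4), let $\phi_n\to0$ weakly in $\cX$. Such a sequence is uniformly bounded and tends to zero pointwise, so $\|m\phi_n\|_2\to0$. Then $\psi_n=U(m\phi_n)$ tends to zero weakly, and $\|\psi_n'\|_2\to0$ by (1). Hence $m\psi_n$, $m'\psi_n$, and $m\psi_n'$ all tend to zero in $L^2$.
\end{proof}

\subsection{The Linearized Equation}

\begin{lemma}\label{l:invertible}
Let $p$ be a real solution at $E\in\cS$ with $K\lambda(E,p)\le1$. Suppose that $m(u)=\E[e^{-\iu uW}]$ belongs to $\cX$. Then $\phi\mapsto\phi-KU(m\phi)$ is invertible on $\cX$.
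\end{lemma}

\begin{proof}
After conjugating by $U$, we must invert $I-KmU$. Since $(mU)^2$ is compact, it suffices by the Fredholm alternative to prove injectivity. Suppose that $\phi=Km\,U\phi$ with $\phi\neq0$. Evaluating at zero gives $\phi(0)=K\phi(0)$, so $\phi(0)=0$.

Let $F=\cL\phi$, and write $F^M=M'\cdot(F\circ M)$ for an automorphism $M$ of $\bbH$. We have $\cL(m\psi)(\zeta)=\E[\cL\psi(\zeta-W)]$ for $\psi\in\cX$, and $M_w'(\zeta)=(\zeta-w)^{-2}$. So Lemma~\ref{l:hankel}(2) gives
\begin{equation}\label{e:oneform}
F=K\,\E\big[F^{M_W}\big].
\end{equation}
Let $dA$ denote Euclidean area. By Plancherel's theorem and the bound $|\phi(u)|^2\le u\|\phi'\|_2^2$,
\begin{equation}\label{e:bergman}
\int_\bbH|F^M|^2\,dA=\int_\bbH|F|^2\,dA=\pi\int_0^\infty\frac{|\phi(u)|^2}{u}\,du\in(0,\infty).
\end{equation}
For $x\in\R$, define a weighted $L^2$ norm by
\[
\|F\|_x^2=\int_\bbH|F(\zeta)|^2P_\zeta(x)\,dA(\zeta),
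\]
and set $N(x)=\|F\|_x$. Since $\int_\R P_\zeta(x)\,dx=\pi$, we have $N\in L^2(\R)$. A change of variables and \eqref{e:poisson} give
\[
\|F^M\|_x=|M'(x)|^{1/2}N(Mx).
\]
This is exactly the transformation rule in \eqref{e:Tmobius}. Minkowski's inequality in \eqref{e:oneform} therefore yields
\begin{equation}\label{e:domination}
N(x)\le K\,\E\big[\|F^{M_W}\|_x\big]=K(TN)(x).
\end{equation}
But $\langle KTN,Jh\rangle=K\lambda\langle N,Jh\rangle\le\langle N,Jh\rangle$, and $Jh>0$ almost everywhere. So equality holds in \eqref{e:domination} for almost every $x$.

Fix such an $x$ with $N(x)<\infty$. Equality in the triangle inequality for the Hilbert norm $\|\cdot\|_x$ forces $F^{M_W}=c(W)F$ almost surely, for some $c(W)\ge0$. By \eqref{e:bergman}, $c(W)=1$. Then \eqref{e:oneform} reads $F=KF$, which is impossible because $K\ge2$.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Proposition~\ref{p:analytic}]
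\emph{Step 1.} Let $b_z(u)=\E[e^{\iu u(z-V)}]$, and let $a$ be as in the definition of strip-analyticity. Shifting the contour gives
\[
b_z(u)=e_{z+\iu a}(u)\int_\R\rho(x-\iu a)e^{-\iu ux}\,dx .
\]
The integral belongs to $\cX$, since $(1+|x|)\rho(x-\iu a)\in L^2(\R)$. Thus $z\mapsto b_z$ is a holomorphic map from $\{\Im z>-a\}$ to $\cX$, and
\[
\Psi(z,f)=f-U\big(b_zf^K\big)
\]
is a holomorphic map from $\{\Im z>-a\}\times\cX$ to $\cX$.

For $z\in\bbH$, let $f_z=\widehat{\Gamma_0(z)}$. Since $\Gamma_0(z)$ is bounded, so are $f_z$ and $f_z'$, and hence $b_zf_z^K\in\cX$. By \eqref{e:schur}, $\Gamma_0(z)=-1/Z$ with $\widehat Z=b_zf_z^K$. Lemma~\ref{l:hankel}(3) shows that $f_z\in\cX$ and $\Psi(z,f_z)=0$. Also,
\begin{equation}\label{e:dos}
\E[\Gamma_0(z)]=\iu\int_0^\infty b_z(u)f_z(u)^K\,du .
\end{equation}

\emph{Step 2.} Let $p$ attain the infimum defining $\Lambda(E_0)$, and let $f$ be its characteristic function on $[0,\infty)$. Take $z=E_0+\iu\eta$ with $\eta\downarrow0$. By Proposition~\ref{p:loc}, $f_z\to f$ pointwise. Since $|f_z|\le1$, the functions $b_zf_z^K$ converge in $L^2$. By Lemma~\ref{l:hankel}(1), the derivatives $f_z'$ are then Cauchy in $L^2$. It follows that
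\[
(b_zf_z^K)'=b_z'f_z^K+Kb_zf_z^{K-1}f_z'
\]
converges in $L^2$. So $b_zf_z^K$ converges in $\cX$, and hence $f_z\to f$ in $\cX$. In particular, $\Psi(E_0,f)=0$.

\emph{Step 3.} The derivative of $\Psi$ in its second variable at $(E_0,f)$ is $\phi\mapsto\phi-KU(m\phi)$, where $m=b_{E_0}f^{K-1}=\E[e^{-\iu uW}]$. It is invertible by Lemma~\ref{l:invertible}. The holomorphic implicit function theorem gives a disc $\Delta$ about $E_0$ and a holomorphic map $z\mapsto\tilde f_z\in\cX$ on $\Delta$, whose graph is the zero set of $\Psi$ near $(E_0,f)$.

By Step~2, $\tilde f_z=f_z$ for $z=E_0+\iu\eta$ with $\eta$ small. For each $u$, the function $z\mapsto f_z(u)$ is holomorphic on $\bbH$. So $\tilde f_z=f_z$ throughout $\Delta\cap\bbH$. In particular, \eqref{e:dos} continues holomorphically to $\Delta$.

\emph{Step 4.} Let $E\in I=\Delta\cap\R$. For $z\in\bbH$, the function $f_z$ is the restriction to $[0,\infty)$ of the characteristic function of $\Re\Gamma_0(z)+\tau\Im\Gamma_0(z)$, where $\tau$ is an independent standard Cauchy variable. (This is the Cauchy projection; see \cite{MD94,DS25}.) Let $z=E+\iu\eta\to E$. Since $\tilde f_E$ is continuous, L\'evy's theorem shows that it is the restriction of the characteristic function of a law $p_E$ on $\R$. By $\Psi(E,\tilde f_E)=0$ and Lemma~\ref{l:hankel}(3), $p_E$ is a real solution at $E$.

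Set $\ell(E)=K\lambda(E,p_E)$, so that $\Lambda\le\ell$. Suppose that $\Lambda(E)\le1$. By Proposition~\ref{p:loc}, a minimizing real solution is the limit law of $\Gamma_0(E+\iu\eta)$, so it equals $p_E$. Hence $\Lambda(E)=\ell(E)$.

It remains to show that $\ell$ is analytic. Under the Fourier transform, the operator $R_\nu$ associated with $p_E$ is a reflection followed by multiplication by $m_E(u)=\E[e^{-\iu uW}]$. We have $m_E=b_E\tilde f_E^{K-1}$ on $[0,\infty)$, and $m_E(-u)=\overline{m_E(u)}$. So $m_E$ is real-analytic in $E$ in the supremum norm, and $T$ is real-analytic in $E$ in the operator norm. At $E_0$, the leading eigenvalue is simple and strictly dominant, by Lemma~\ref{l:operator}(2). Analytic perturbation theory \cite[Chapter VII]{Kat76} shows that $\ell$ is real-analytic, after shrinking $I$.
\end{proof}

\section{Monotonicity at Large Degree}\label{s:large}

We now take $t=g(K\ln K)^{-1}$ and set $L=4\ln(1/t)$. Then $L$ is of order $\ln K$, and $\kappa=KtL$. All constants depend only on the quantities listed in Proposition~\ref{p:large}. The plan follows \cite{AL25}: we compare the densities $\nu$ at two energies, describe the eigenfunction, and deduce monotonicity. Working directly in $L^2(\R)$ shortens each step. The leading asymptotics of $\lambda$ go back to \cite{ATA73,Bap14}.

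\begin{proof}[Proof of Proposition~\ref{p:large}]
Let $Y=X_1+\dots+X_{K-1}$, so that $\nu(w)=\E[\rho(w+E+Y)]$. Then $\nu$ and $\nu'$ are bounded by $C$ in $L^1$ and in $L^\infty$. Since $\P(|X_i|>r)\le2\|\rho\|_\infty t^2/r$, we have
\begin{equation}\label{e:Ysmall}
\E\big[\min(1,|Y|)\big]\le CKt^2L\le C/K,\qquad |\nu(0)-\rho(E)|\le C/K .
\end{equation}

\emph{Step 1.} Let $p$ and $\tilde p$ be real solutions at $E\le\tilde E$. We mark the objects associated with $\tilde p$ by a tilde. Since $|x|p(x)=t(Jq)(x)$, we have $\|x(p-\tilde p)\|_2=t\|q-\tilde q\|_2$. Let
\[
Q(x)=\int_{-\infty}^x(p-\tilde p)=-\int_x^\infty(p-\tilde p).
\]
Hardy's inequality on each half-line gives $\|Q\|_2\le2t\|q-\tilde q\|_2$.

Change the law of one summand $X_i$ from $p$ to $\tilde p$. After an integration by parts, the resulting change in $q$ or $\nu$ is an average of translates of $w\mapsto\int\rho'(w+x)Q(x)\,dx$. Its $L^2$ norm is at most $\|\rho'\|_1\|Q\|_2$, and its $L^\infty$ norm is at most $\|\rho'\|_2\|Q\|_2$. Therefore,
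\[
\|q-\tilde q\|_2\le\|\rho'\|_2(\tilde E-E)+2Kt\|\rho'\|_1\|q-\tilde q\|_2 .
\]
Since $Kt=g/\ln K$, for large $K$ this gives $\|q-\tilde q\|_2\le C(\tilde E-E)$. Taking $E=\tilde E$ proves (1). The same replacements give
\begin{equation}\label{e:nudiff}
\tilde\nu(w)-\nu(w)=\E\big[\rho(w+\tilde E+Y)-\rho(w+E+Y)\big]+\sigma(w),\qquad
\|\sigma\|_2+\|\sigma\|_\infty\le\frac{C(\tilde E-E)}{L}.
\end{equation}

\emph{Step 2.} Let $E\in\cS$, and set $\|f\|_*=\|f\|_\infty+\|f'\|_\infty+\|f\|_2$. Young's inequality gives $\|R_\nu f\|_*\le C\min(\|f\|_1,\|f\|_2)$. Since $\lambda h=R_\nu Jh$, we have $\|h\|_*<\infty$ and $h(0)>0$. Normalize $h$ by $h(0)=1$, and define $r$ by
\begin{equation}\label{e:shape}
\frac{Jh}{tL}=\varpi+\frac rL,\qquad \varpi(y)=\frac{\one\{t^2<|y|<1\}}{L|y|}.
\end{equation}
Note that $\varpi$ is a probability density.

For $t^2<|y|<1$, we have $|r(y)|\le\|h'\|_\infty t^2/y^2$. The integral of $|r|$ over $|y|<t^2$ equals $\int_{|x|>1}h(x)|x|^{-1}dx\le\sqrt2\|h\|_2$. Hence
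\begin{equation}\label{e:remainder}
\int_{-1}^1|r(y)|\,dy\le C\|h\|_*,\qquad |r(y)|\le\frac{\|h\|_*}{|y|}\quad\text{for }|y|>1 .
\end{equation}
Let $\theta=\lambda/(tL)$, so that $\Lambda(E)=\kappa\theta$ and $\theta h=R_\nu\varpi+L^{-1}R_\nu r$. Taking norms in this identity, and evaluating it at zero, gives
\[
\theta\|h\|_*\le C+\frac{C\|h\|_*}{L},\qquad |\theta-\nu(0)|\le\frac{C\|h\|_*}{L}.
\]
If $\theta\ge L^{-1/2}$ and $K$ is large, it follows that
\begin{equation}\label{e:theta}
\|h\|_*\le C/\theta,\qquad |\theta-\nu(0)|\le C/(\theta L).
\end{equation}
So in every case $\theta\le\nu(0)+CL^{-1/2}$.

For a lower bound, let $f=\one_{[-1/L,1/L]}$. Restricting \eqref{e:T} to $t^2L\le|y|\le1/L$ gives
\[
Tf\ge\big(\nu(0)-C/L\big)\,t\,(L-4\ln L)\,f .
\]
Pairing with $Jh$ gives $\theta\ge\nu(0)-CL^{-1}\ln L$. With \eqref{e:Ysmall}, this proves the first bound in (2). If $\rho(E)\ge\delta^2$, then $\theta\ge\delta^2/2$ for large $K$. In that case \eqref{e:theta} gives the second bound in (2), and also $\|h\|_*\le C$.

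\emph{Step 3.} Let $E<\tilde E$ lie in $I_j$. We suppose that $\rho'\ge\delta$ near $\fE_j$; the other case is the same with signs reversed. By \eqref{e:Ysmall} and \eqref{e:nudiff}, for large $K$,
\begin{equation}\label{e:sign}
\|\tilde\nu-\nu\|_2+\|\tilde\nu-\nu\|_\infty\le C(\tilde E-E),\qquad
\tilde\nu(w)-\nu(w)\ge\frac\delta2(\tilde E-E)\quad\text{for }|w|\le\frac\delta2 .
\end{equation}
Let $k=Jh/(tL)$ and $\tilde k=J\tilde h/(tL)$. Then $R_\nu k=\theta h$ and $R_{\tilde\nu}\tilde k=\tilde\theta\tilde h$. Since $R_\nu$ and $J$ are self-adjoint,
\begin{equation}\label{e:difference}
(\tilde\theta-\theta)\langle k,\tilde h\rangle=\iint(\tilde\nu-\nu)(x+y)\,k(x)\tilde k(y)\,dx\,dy .
\end{equation}
Let $k_0=\varpi\one_{[-\delta/4,\delta/4]}$, which has mass at least $1-C/L$. By \eqref{e:shape} and \eqref{e:remainder}, each of $k$ and $\tilde k$ has the form $k_0+k_1+k_2$ with $\|k_1\|_1+\|k_2\|_{4/3}\le C/L$.

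We expand the right side of \eqref{e:difference} accordingly. The term with $k_0$ in both places is bounded below using the second bound in \eqref{e:sign}. The other terms are bounded in absolute value using Young's inequality and the first bound in \eqref{e:sign}. The right side is therefore at least $(\delta/2-C/L)(\tilde E-E)>0$. Since $\langle k,\tilde h\rangle>0$, we conclude that $\Lambda(\tilde E)>\Lambda(E)$, which proves (3).
\end{proof}

\end{document}
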